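\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ch}{\mathrm{ch}}

\title{Fano manifolds of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^{n+c}$ be a smooth variety of dimension $n$ that is not of
general type. We show that $X$ is a complete intersection if
$c\leqslant\sqrt{n}$ and $n$ exceeds an absolute constant. For Fano manifolds
of index at least $c-1$, a lower bound on $n$ that is linear in $c$ is enough.
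\end{abstract}

\maketitle

\section{Introduction.}

Let $X\subset\PP^{N}$ be a smooth subvariety\footnote{We work over $\CC$.
Varieties are irreducible and projective.} of dimension $n$ and codimension
$c\geqslant 1$, where $n\geqslant c+2$. The hyperplane class $H$ generates
$\mathrm{Pic}(X)$ (see \cite{La73}), so
$$
-K_{X}\sim rH
$$
for an integer $r$. Thus $X$ is a Fano manifold of index $r$ if
$r\geqslant 1$, a Calabi--Yau manifold if $r=0$, and of general type otherwise.
Hartshorne conjectured in \cite{Ha74} that $X$ is a complete intersection if
$n\geqslant 2c+1$. Ionescu and Russo singled out the Fano case as a separate
conjecture (see \cite{IR09}). In codimension two it is covered by a theorem of
Ballico and Chiantini \cite{BC83}.

\begin{theorem}
If $r\geqslant 0$, $c=2$ and $n\geqslant 4$, then $X$ is a complete
intersection.
\end{theorem}

Our main theorem applies in every codimension.

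\begin{theorem}
\label{theorem:main}
There is an absolute constant $C$ such that $X$ is a complete intersection
whenever
$$
r\geqslant 0,\qquad n\geqslant Cc,\qquad n\geqslant (c-1)(c-r).
$$
\end{theorem}

\begin{corollary}
If $n\geqslant C^{2}$ and $c\leqslant\sqrt{n}$, then $X$ is a complete
intersection or is of general type.
\end{corollary}

So in each codimension, Hartshorne's conjecture holds for all Fano and
Calabi--Yau manifolds of large dimension. We do not reach the conjectured
bound $n\geqslant 2c+1$. The constant $C$ comes from a compactness argument,
and we give no value for it.

\begin{example}
Suppose that $X$ is cut out as a scheme by forms of degree $d$, where
$cd\leqslant n$ and $n\geqslant Cc$. The conormal bundle twisted by
$\OO_{X}(d)$ is globally generated, so $N+1-r\leqslant cd$ and $r>c$. Hence
$X$ is a complete intersection. In \cite{BEL91} this conclusion is obtained
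for $2cd\leqslant N$.
\end{example}

In arbitrary codimension, $X$ is also known to be a complete intersection when
$n$ is large in terms of $\deg X$ (see \cite{BV74}, \cite{Ba75}), when $X$ is
cut out by at most $N/2$ equations (see \cite{Fa81}), and when
$n\geqslant 2c+1$ and $X$ is cut out by quadrics (see \cite{IR13}). We know of
no earlier bound on $n$, depending on $c$ alone, that covers all Fano
manifolds for every $c$. Our first step is to show that $X$ has the Chern
classes of a complete intersection.

\begin{proposition}
\label{proposition:roots}
There is an absolute constant $C\geqslant 3$ with the following property. If
$r\geqslant 0$ and $n\geqslant Cc$, then the total Chern class of the normal
bundle of $X$ equals $\prod_{j=1}^{c}(1+d_{j}H)$ in $H^{*}(X,\ZZ)$ for some
positive integers $d_{1},\ldots,d_{c}$.
\end{proposition}

We then find equations of degrees $d_{1},\ldots,d_{c}$ one at a time, using
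multisecant lines that lie in the zero locus of the equations already found.

Several ingredients have a history. Schwarzenberger's integrality conditions
and the positivity of the normal bundle were used in codimension two in
\cite{HS85}. Counting multisecant lines through a point by twisted top Chern
classes is Ran's idea (see \cite{Ra83}). Iterated cones and residual
intersections appear in Pukhlikov's bounds for multiplicities on hypersurfaces
(see \cite{Pu02}).

\section{Preliminaries.}

From now on $n\geqslant 3c$ and $r\geqslant 0$. We need the Barth--Larsen
theorem in the following form (see \cite{La73} and \S 9 in \cite{FL81}).

\begin{theorem}
\label{theorem:Larsen}
One has $\pi_{i}(\PP^{N},X)=0$ for $i\leqslant n-c+1$. The restriction map
$H^{i}(\PP^{N},\ZZ)\to H^{i}(X,\ZZ)$ is bijective for $i\leqslant n-c$.
\end{theorem}

Let $\NN$ be the normal bundle of $X$, and put $E=\NN(-1)$. By
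Theorem~\ref{theorem:Larsen}, there are integers $e_{0}=1,e_{1},\ldots,e_{c}$
with $c_{i}(E)=e_{i}H^{i}$. Define algebraic integers $\beta_{j}$ and
$\alpha_{j}$ by
$$
\sum_{i=0}^{c}e_{i}z^{i}=\prod_{j=1}^{c}(1+\beta_{j}z),\qquad
\alpha_{j}=\beta_{j}+1.
$$
The adjunction and self-intersection formulas give
\begin{equation}
\label{equation:sum-product}
e_{1}=\sum_{j=1}^{c}\beta_{j}=n+1-r,\qquad \prod_{j=1}^{c}\alpha_{j}=\deg X.
\end{equation}
Let $\iota:X\to\PP^{N}$ be the inclusion, and let $h$ denote the hyperplane
class of a projective space. By Grothendieck--Riemann--Roch,
\begin{equation}
\label{equation:GRR}
\ch(\iota_{*}\OO_{X})=\prod_{j=1}^{c}\big(1-\exp(-\alpha_{j}h)\big),\qquad
\ch(\iota_{*}E)=\ch(\iota_{*}\OO_{X})\sum_{j=1}^{c}\exp(\beta_{j}h).
\end{equation}

\begin{lemma}
\label{lemma:traces}
Let $Q\in\mathbb{Q}[x]$ satisfy $Q(\ZZ)\subset\ZZ$. Then
$\sum_{j}Q(\beta_{j})$ lies in $\ZZ$ if $\deg Q\leqslant (n-c)/2$, and it lies
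in $\ZZ[1/\deg X]$ if $\deg Q\leqslant n$.
\end{lemma}

\begin{proof}
It suffices to treat the numbers $B_{k}=\sum_{j}\binom{\beta_{j}}{k}$. Put
$u=\exp(h)-1$, so that $\sum_{j}\exp(\beta_{j}h)=\sum_{k}B_{k}u^{k}$. The
Chern character identifies the topological $K$-ring of $\PP^{m}$ with
$\ZZ[u]/(u^{m+1})$.

Let $m=\lfloor (n-c)/2\rfloor$. By Theorem~\ref{theorem:Larsen}, a linear
embedding $\PP^{m}\to\PP^{N}$ is homotopic to a continuous map
$g:\PP^{m}\to X$. Then $g^{*}H=h$ and $\ch(g^{*}E)=\sum_{k}B_{k}u^{k}$, which
proves the first assertion.

By \eqref{equation:GRR}, we have $\ch(\iota_{*}\OO_{X})=u^{c}w$, where
$w\in\ZZ[u]/(u^{n+1})$ has constant term $\deg X$, and $w\sum_{k}B_{k}u^{k}$
also lies in $\ZZ[u]/(u^{n+1})$. Since $w$ is invertible over $\ZZ[1/\deg X]$,
the second assertion follows.
\end{proof}

\begin{remark}
\label{remark:positivity}
The bundle $E$ is a quotient of $T_{\PP^{N}}(-1)\vert_{X}$, so it is globally
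generated. Hence the Schur polynomials satisfy
$s_{\lambda}(\beta_{1},\ldots,\beta_{c})\geqslant 0$ for
$|\lambda|\leqslant n$ (see Example~12.1.7 in \cite{Fu98}). In particular,
every $e_{i}$ is non-negative, and so no $\beta_{j}$ is a negative real
number.
\end{remark}

Write $f^{\lambda/\mu}$ for the number of standard tableaux of skew shape
$\lambda/\mu$, which is zero unless $\mu\subset\lambda$. The next formula is
due to Okounkov and Olshanski (see \S 8 and \S 11 in \cite{OO98}).

\begin{theorem}
\label{theorem:OO}
Let $\lambda$ be a partition of $n$, and let $1\leqslant i\leqslant n$. Then
$$
\frac{f^{\lambda/(1^{i})}}{f^{\lambda}}=\frac{(n-i)!}{n!}
\sum_{j_{1}<\cdots<j_{i}}(\lambda_{j_{1}}+i-1)(\lambda_{j_{2}}+i-2)\cdots
\lambda_{j_{i}}.
$$
\end{theorem}

A real sequence $\gamma_{0}=1,\gamma_{1},\gamma_{2},\ldots$ is totally
positive if all minors of the matrix $(\gamma_{j-i})_{i,j\geqslant 0}$ are
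non-negative, where $\gamma_{i}=0$ for $i<0$. Such sequences are classified in
\cite{ASW52} and \cite{Ed52}. We need only the entire case.

\begin{theorem}
\label{theorem:Edrei}
If $(\gamma_{i})$ is totally positive and $\sum\gamma_{i}z^{i}$ is an entire
function, then it equals $\exp(a_{0}z)\prod_{j\geqslant 1}(1+a_{j}z)$, where
all $a_{j}\geqslant 0$ and $\sum_{j\geqslant 0}a_{j}=\gamma_{1}$.
\end{theorem}

Finally, we recall the residual intersection formula (Theorem~9.2 in
\cite{Fu98}). Here $c_{\bullet}$ denotes the total Chern class.

\begin{theorem}
\label{theorem:residual}
Let $X\subset Y$ be a regular embedding of codimension $b$ with normal bundle
$\NN'$, and let $\varphi:\Gamma\to Y$ be a morphism from a variety of
dimension $m+b$. Suppose that the ideal sheaf of $\varphi^{-1}(X)$ is
$\mathcal{I}_{D}\cdot\mathcal{I}_{R}$, where $D$ is an effective Cartier
divisor, possibly empty, and $R$ is a closed subscheme. Then the refined
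product $X\cdot_{Y}\Gamma\in A_{m}(\varphi^{-1}(X))$ is the sum of
$$
\big\{c_{\bullet}(\varphi^{*}\NN')\,c_{\bullet}(\OO_{\Gamma}(D))^{-1}\cap[D]\big\}_{m}
$$
and a class coming from $A_{m}(R)$.
\end{theorem}

\section{Chern roots.}

This section is devoted to Proposition~\ref{proposition:roots}.

\begin{lemma}
\label{lemma:coefficients}
For $1\leqslant i\leqslant c$ one has
$0\leqslant e_{i}/n^{i}\leqslant (6/i+6c/n)^{i}$.
\end{lemma}

\begin{proof}
If $e_{1}=0$, then $E$ is trivial, so let $e_{1}>0$. Pieri's rule gives
$$
e_{i}e_{1}^{n-i}=\sum_{\lambda}f^{\lambda/(1^{i})}s_{\lambda}(\beta),\qquad
e_{1}^{n}=\sum_{\lambda}f^{\lambda}s_{\lambda}(\beta),
$$
where $\lambda$ runs over the partitions of $n$ with at most $c$ parts. All
the $s_{\lambda}(\beta)$ are non-negative. For such $\lambda$, the sum in
Theorem~\ref{theorem:OO} is at most the $i$-th elementary symmetric function
of $\lambda_{1}+i,\ldots,\lambda_{c}+i$, hence at most $(n+ci)^{i}/i!$.
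Therefore
$$
e_{i}\leqslant\Big(\frac{e_{1}}{n-i+1}\Big)^{i}\,\frac{(n+ci)^{i}}{i!}.
$$
It remains to use $e_{1}\leqslant n+1\leqslant 2(n-i+1)$ and
$i!\geqslant (i/3)^{i}$.
\end{proof}

Suppose that Proposition~\ref{proposition:roots} is false. By
Remark~\ref{remark:positivity}, there is then a sequence of varieties $X$ with
$r\geqslant 0$ and $c/n\to 0$, each having some $\beta_{j}\notin\ZZ$. Limits
and the symbols $o$ and $O$ refer to this sequence, and we pass to
subsequences freely. Order the roots so that
$|\beta_{1}|\geqslant|\beta_{2}|\geqslant\cdots$, and put $\beta_{j}=0$ for
$j>c$.

\begin{lemma}
\label{lemma:location}
We may assume that $\beta_{j}/n\to a_{j}$ for every $j\geqslant 1$, where the
$a_{j}$ are non-negative real numbers and
$\sum_{j\geqslant 1}a_{j}\leqslant 1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:coefficients} and $c/n\to 0$, the polynomials
$\sum e_{i}(z/n)^{i}=\prod(1+\beta_{j}z/n)$ are uniformly bounded on every
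disc. So we may assume that they converge locally uniformly to an entire
function $\sum\gamma_{i}z^{i}$, where $\gamma_{1}\leqslant 1$ by
\eqref{equation:sum-product}.

A fixed minor of the matrix $(e_{j-i})$ is zero or a skew Schur polynomial in
the $\beta_{j}$. By the Littlewood--Richardson rule it is a non-negative
combination of Schur polynomials of a fixed degree, so it is non-negative for
large $n$. Thus $(\gamma_{i})$ is totally positive. Now apply
Theorem~\ref{theorem:Edrei} and Hurwitz's theorem on the convergence of zeros.
\end{proof}

Since $a_{j}\leqslant 1/j$, we obtain the following.

\begin{corollary}
\label{corollary:small}
Fix $\varepsilon>0$. Far enough along the sequence, $|\beta_{j}|\leqslant 2n$
for all $j$, and $|\beta_{j}|\leqslant\varepsilon n$ for all
$j>1/\varepsilon$.
\end{corollary}

Let $\theta_{1},\ldots,\theta_{\delta}$ be the distinct non-integers among the
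$\beta_{j}$, and let $\mu_{1},\ldots,\mu_{\delta}$ be their multiplicities.
They form a Galois-stable set of algebraic integers, so
$2\leqslant\delta\leqslant c$. Put
$$
\Lambda=\prod_{j=1}^{\delta}\mu_{j}\cdot\prod_{j<l}(\theta_{j}-\theta_{l})^{2}
\cdot\prod_{a=0}^{\delta-1}(a!)^{-2}\ne 0.
$$
For every polynomial $Q$, Vandermonde's formula gives
$$
\Lambda\prod_{j=1}^{\delta}Q(\theta_{j})=
\det\Big(\sum_{j=1}^{\delta}\mu_{j}\,Q(\theta_{j})\binom{\theta_{j}}{a}
\binom{\theta_{j}}{b}\Big)_{0\leqslant a,b<\delta}.
$$
Lemma~\ref{lemma:traces} remains true when the integer roots are left out of
the sum. So if $Q(\ZZ)\subset\ZZ$, then
\begin{equation}
\label{equation:norm}
\Lambda\prod_{j=1}^{\delta}Q(\theta_{j})\in
\begin{cases}
\ZZ&\text{if }\deg Q+2\delta\leqslant (n-c)/2,\\
\ZZ[1/\deg X]&\text{if }\deg Q+2\delta\leqslant n.
\end{cases}
\end{equation}
On the other hand,
$$
|\Lambda|\leqslant c^{\delta}\prod_{a=0}^{\delta-1}\Big(\frac{(4n)^{a}}{a!}\Big)^{2}
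\leqslant c^{\delta}\Big(\frac{12n}{c}\Big)^{2c\delta},
$$
and hence $\log|\Lambda|\leqslant o(n\delta)$.

We will take $Q$ to be a binomial coefficient. Consider the continuous
function
$$
\Phi(y)=1+\int_{0}^{1}\log|y-t|\,dt,\qquad y\in\CC.
$$
For real $y$ it equals $y\log|y|+(1-y)\log|1-y|$. Thus $\Phi<0$ on $(0,1)$,
while $\Phi(1/2)=-\log 2$ and $\Phi(3/2)=\log(3\sqrt{3}/2)<2\log 2$. As
$k\to\infty$, we have
\begin{equation}
\label{equation:binomial}
\frac{1}{k}\log\Big|\binom{ky}{k}\Big|\leqslant\Phi(y)+o(1)
\end{equation}
uniformly for $y$ in a compact set. Indeed,
$\binom{ky}{k}=\frac{k^{k}}{k!}\prod_{l=0}^{k-1}(y-l/k)$. Bound
$\log|y-l/k|$ by $\log(|y-l/k|+\eta)$, pass from Riemann sums to the integral,
and let $\eta$ decrease to $0$. The last limit is uniform by Dini's theorem.

\begin{lemma}
The number $\delta$ is bounded along the sequence.
\end{lemma}

\begin{proof}
Suppose that $\delta\to\infty$. Put $k=2\lfloor n/6\rfloor$ and
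$Q(x)=\binom{x+k/2}{k}$. By \eqref{equation:norm}, the number
$\Lambda\prod Q(\theta_{j})$ is eventually an integer. It is non-zero, because
the roots of $Q$ are integers.

Choose $\varepsilon>0$ such that $\Phi(y)\leqslant -1/2$ for
$|y-1/2|\leqslant 4\varepsilon$. By Corollary~\ref{corollary:small}, the
points $1/2+\theta_{j}/k$ stay in a compact set, and all but at most
$1/\varepsilon$ of them lie in this disc. Then \eqref{equation:binomial} gives
$$
0\leqslant\log\Big|\Lambda\prod Q(\theta_{j})\Big|\leqslant
-k\delta/2+O(n)+o(n\delta),
$$
which is impossible.
\end{proof}

We may now assume that $\delta$ is constant and that $\theta_{j}/n\to t_{j}$.
By Lemma~\ref{lemma:location}, we can arrange that
$t_{1}\geqslant\cdots\geqslant t_{\delta}\geqslant 0$, and we have
$\sum t_{j}\leqslant 1$.

\begin{lemma}
\label{lemma:quadratic}
One has $\delta=2$, $t_{1}=1$ and $t_{2}=0$.
\end{lemma}

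\begin{proof}
Let $\omega$ be the number of primes dividing $\deg X$. We first check that
$\omega\log n=o(n)$. By \eqref{equation:sum-product}, such a prime divides
either one of those $\alpha_{j}$ that are integers, or the non-zero integer
$\prod_{j=1}^{\delta}(\theta_{j}+1)$. Fix $\varepsilon>0$. The latter integer
and the at most $1/\varepsilon$ integers $\alpha_{j}>\varepsilon n+1$ have
$O(\log n)$ prime factors in all. The remaining primes are at most
$\varepsilon n+1$, and their number is at most
$(\varepsilon+o(1))n/\log n$. This proves the claim.

Fix $\sigma\in\mathbb{R}$. Put $s=\lfloor\sigma n\rfloor$,
$k=\lfloor(n-c)/2\rfloor-2\delta$, and
$$
A=\Lambda^{2}\prod_{j=1}^{\delta}\binom{\theta_{j}+s}{2k}\ne 0.
$$
Applying \eqref{equation:norm} to $1$ and to $\binom{x+s}{2k}$, we get
$A\in\ZZ[1/\deg X]$. Applying it to the two factors on the right of
$$
\binom{2k}{k}\binom{x+s}{2k}=\binom{x+s}{k}\binom{x+s-k}{k},
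$$
we get $\binom{2k}{k}^{\delta}A\in\ZZ$. Every prime power dividing
$\binom{2k}{k}$ is at most $2k\leqslant n$. Hence the denominator of $A$ is at
most $n^{\omega\delta}$, and $\log|A|\geqslant -o(n)$. Since $2k/n\to 1$, the
inequality \eqref{equation:binomial} yields
$$
\sum_{j=1}^{\delta}\Phi(t_{j}+\sigma)\geqslant 0.
$$

If $t_{1}<1$, this fails for $0<\sigma<1-t_{1}$. So $t_{1}=1$, and the other
$t_{j}$ vanish. Taking $\sigma=1/2$, we obtain
$(\delta-1)\log 2\leqslant\Phi(3/2)<2\log 2$, whence $\delta=2$.
\end{proof}

Thus $\theta_{1}$ and $\theta_{2}$ are conjugate quadratic irrationals. They
are real, since their moduli differ, and so they are positive by
Remark~\ref{remark:positivity}. We have $\mu_{1}=1$ by
Lemma~\ref{lemma:location}, and $\mu_{2}=\mu_{1}$ by conjugacy. Put
$\alpha=\theta_{2}+1$ and $\alpha'=\theta_{1}+1$. The other $\alpha_{j}$ are
positive integers $d_{1},\ldots,d_{c-2}$. The integer
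$$
\rho=N+1-\sum_{j=1}^{c-2}d_{j}=r+\alpha+\alpha'
$$
satisfies $\alpha'\leqslant\rho\leqslant N+1$, so $\rho/N\to 1$.

Let $P$ be the Hilbert polynomial of a complete intersection of type
$(d_{1},\ldots,d_{c-2})$ in $\PP^{N}$. By \eqref{equation:GRR},
$$
\chi(\OO_{X}(t))=P(t)-P(t-\alpha)-P(t-\alpha')+P(t-\alpha-\alpha').
$$
Since $\alpha+\alpha'\in\ZZ$, the number $P(t-\alpha)+P(t-\alpha')$ is an
integer for every $t\in\ZZ$. The next lemma contradicts this.

\begin{lemma}
Let $t=\lfloor\alpha\rfloor$. Then $0<P(t-\alpha)+P(t-\alpha')<1$ far enough
along the sequence.
\end{lemma}

\begin{proof}
Put
$$
G(x)=(1+x)^{-N-1}\prod_{j=1}^{c-2}\big(1-(-x)^{d_{j}}\big),\qquad
J(s)=\int_{0}^{\infty}G(x)x^{s-1}dx
$$
for $0<s<\rho$. The rational function $G$ has its only pole at $-1$ and
vanishes to order $\rho$ at infinity, so it is a finite sum
$\sum_{l\geqslant\rho}g_{l}(1+x)^{-l}$. As $G(-x)$ is the Hilbert series of
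the complete intersection, we have $P(v)=\sum g_{l}\binom{v+l-1}{l-1}$. The
beta integral and the reflection formula give
\begin{equation}
\label{equation:beta}
\frac{\sin\pi s}{\pi}\int_{0}^{\infty}\frac{x^{s-1}\,dx}{(1+x)^{l}}
=\frac{\sin\pi s}{\pi}\,\mathrm{B}(s,l-s)=\binom{l-1-s}{l-1}.
\end{equation}
Therefore $P(-s)=\frac{\sin\pi s}{\pi}J(s)$. Moreover,
$|G(x)|\leqslant(1+x)^{-\rho}$ for $x\geqslant 0$, so
$|J(s)|\leqslant\mathrm{B}(s,\rho-s)$.

Now let $s=\alpha-t\in(0,1)$ and $s'=\alpha'-t$. Since $s+s'\in\ZZ$, the
number to be estimated is
$$
\frac{\sin\pi s}{\pi}\big(J(s)\pm J(s')\big).
$$
We have $s'\to\infty$. Also $\rho-s'=r+\alpha+t>2$, because $r\geqslant 0$ and
$\alpha>1$. The function $\mathrm{B}(v,\rho-v)$ is convex in $v$ and symmetric
about $\rho/2$, so
$$
|J(s')|\leqslant\mathrm{B}(2,\rho-2)=\frac{1}{(\rho-1)(\rho-2)}.
$$

The function $G$ is non-negative on $[0,1]$. On $[0,1/N]$ it is at least
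$(1-1/N)^{c}(1+1/N)^{-N-1}\geqslant 1/8$. The interval $[1,\infty)$
contributes at most $2^{1-\rho}$ to $|J(s)|$. Hence eventually
$J(s)\geqslant 1/(8N)-2^{1-\rho}>|J(s')|$, which gives the lower bound.

For the upper bound, \eqref{equation:beta} gives
$$
\frac{\sin\pi s}{\pi}J(s)\leqslant\prod_{l=1}^{\rho-1}\Big(1-\frac{s}{l}\Big)
\leqslant 1-s,
$$
while $\frac{\sin\pi s}{\pi}|J(s')|\leqslant s|J(s')|<s$.
\end{proof}

This completes the proof of Proposition~\ref{proposition:roots}.

\section{Multisecant lines.}

We now deduce Theorem~\ref{theorem:main}. By
Proposition~\ref{proposition:roots}, the numbers $\alpha_{j}$ are positive
integers, which we order as $d_{1}\leqslant\cdots\leqslant d_{c}$. Apart from
this, we use only the inequalities $r\geqslant 0$, $n\geqslant 3c$ and
$n\geqslant(c-1)(c-r)$.

Let $S$ be the homogeneous coordinate ring of $\PP^{N}$, and let $I\subset S$
be the ideal of $X$. By induction on $i\leqslant c$, we construct forms
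$F_{1},\ldots,F_{i}\in I$ of degrees $d_{1},\ldots,d_{i}$ whose differentials
are linearly independent at every point of $X$. Suppose that this is done for
some $i\geqslant 0$, and let $Y$ be the scheme $F_{1}=\cdots=F_{i}=0$.

\begin{lemma}
\label{lemma:prime}
The ideal $(F_{1},\ldots,F_{i})$ is prime of height $i$.
\end{lemma}

\begin{proof}
Every component of $Y$ has dimension at least $N-i\geqslant c$, so it meets
$X$. But $Y$ is smooth of codimension $i$ along the connected set $X$. Hence
$Y$ is irreducible and generically reduced of codimension $i$. The ideal is a
complete intersection, so it is unmixed, and therefore prime.
\end{proof}

If $i=c$, then $X=Y$ and we are done. Let $i<c$, and put $b=c-i$ and
$d=d_{i+1}$. The embedding $X\subset Y$ is regular of codimension $b$. Its
normal bundle $\NN'$ fits into an exact sequence
\begin{equation}
\label{equation:normal}
0\to\NN'\to\NN\to\bigoplus_{j\leqslant i}\OO_{X}(d_{j})\to 0,
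\end{equation}
so $c_{\bullet}(\NN')=\prod_{j>i}(1+d_{j}H)$ in cohomology.

\begin{lemma}
There is a form $F\in I$ of degree $d$ that does not vanish on $Y$.
\end{lemma}

\begin{proof}
Let $X_{0}\subset\PP^{N}$ be a smooth complete intersection of type
$(d_{1},\ldots,d_{c})$. It has the same Hilbert polynomial as $X$ by
\eqref{equation:GRR}. Both anticanonical divisors are nef, so Kodaira
vanishing gives $h^{0}(\OO_{X}(d))=h^{0}(\OO_{X_{0}}(d))$. The variety $X_{0}$
is projectively normal, and its $(i+1)$-st equation has degree $d$. Thus
$$
h^{0}(\OO_{X}(d))<\dim\big(S/(F_{1},\ldots,F_{i})\big)_{d},
$$
and the assertion follows from Lemma~\ref{lemma:prime}.
\end{proof}

Choose a point $p\in Y$ with $F(p)\ne 0$, so that $p\notin X$. Take
coordinates $(y,z)\in\CC^{N}\times\CC$ in which $p=(0,1)$. For $k\geqslant 0$,
let $M_{k}\subset\PP^{N-1+k}$ be the closed set of points
$(y,z_{1},\ldots,z_{k})$ that satisfy two conditions in the ring $\CC[z]$:
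\begin{itemize}
\item $F_{j}(y,z)=0$ for every $j\leqslant i$;
\item $(z-z_{1})\cdots(z-z_{k})$ divides $G(y,z)$ for every form $G\in I$.
\end{itemize}
No point of $M_{k}$ has $y=0$, because a form $G\in I$ with $G(p)\ne 0$ would
then force $z_{1}=\cdots=z_{k}=0$. So a point of $M_{k}$ is a line in $Y$
through $p$, together with $k$ of its intersection points with $X$, counted
with multiplicity.

\begin{lemma}
\label{lemma:secants}
One has $\dim M_{d}\geqslant c-1$.
\end{lemma}

\begin{proof}
Put $q=N-1-\sum_{j\leqslant i}d_{j}-d(b-1)$. The ordering of the $d_{j}$ and
\eqref{equation:sum-product} give
\begin{multline*}
q=n-\sum_{j\leqslant i}(d_{j}-1)-(d-1)(b-1)\geqslant n-\sum_{j<c}(d_{j}-1)\\
\geqslant n-\frac{c-1}{c}(n+1-r)=\frac{n+(c-1)(r-1)}{c}
\geqslant\frac{(c-1)^{2}}{c}>c-2.
\end{multline*}
Thus $q\geqslant c-1$. We show by induction that
$\dim M_{k}\geqslant q+(d-k)(b-1)$ for $0\leqslant k\leqslant d$. Since
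$p\in Y$, the set $M_{0}\subset\PP^{N-1}$ is defined by
$\sum_{j\leqslant i}d_{j}$ forms of positive degree, which settles the case
$k=0$.

Let $k<d$, and let $V\subset M_{k}$ be a subvariety of dimension
$v\geqslant q+(d-k)(b-1)$. Let $\Gamma\subset\PP^{N+k}$ be the cone over $V$
obtained by adding the coordinate $z$. Its only point with $y=0$ is the
vertex. Hence
$$
\varphi:\Gamma\to Y,\qquad (y,z_{1},\ldots,z_{k},z)\mapsto(y,z),
$$
is a morphism with $\varphi^{*}\OO(1)=\OO(1)$. It sends the vertex to $p$.

Put $\Pi=(z-z_{1})\cdots(z-z_{k})$. For a form $G\in I$, let $G^{[k]}$ be the
quotient of $G(y,z)$ on division by the monic polynomial $\Pi$. The remainder
vanishes on $\Gamma$, so $G=\Pi\,G^{[k]}$ there. Thus the ideal sheaf of
$\varphi^{-1}(X)$ is $\mathcal{I}_{D}\cdot\mathcal{I}_{R}$, where $D$ is cut
on $\Gamma$ by $\Pi$, and $R$ is cut by all the $G^{[k]}$. The scheme $R$
misses the vertex, and its support lies in $M_{k+1}$.

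Let $m=v+1-b$. We compute the degrees of the classes in
Theorem~\ref{theorem:residual}, which depend on $c_{\bullet}(\NN')$ only
through its cohomology class. The class $X\cdot_{\PP^{N}}\Gamma$ has dimension
$v+1-c\geqslant 0$, and its degree is $\deg X\deg V$. By
\eqref{equation:normal} and the excess intersection formula (Theorem~6.3 in
\cite{Fu98}), it equals
$d_{1}\cdots d_{i}\,(\varphi^{*}H)^{i}\cap(X\cdot_{Y}\Gamma)$. Hence
$$
\deg(X\cdot_{Y}\Gamma)=\deg V\prod_{j>i}d_{j}.
$$
Next, $\OO_{\Gamma}(D)=\OO_{\Gamma}(k)$ and $\deg D=k\deg V$. So the degree of
the term supported on $D$ is $k\deg V$ times the coefficient of $h^{b-1}$ in
$(1+kh)^{-1}\prod_{j>i}(1+d_{j}h)$, that is,
$$
\deg V\Big(\prod_{j>i}d_{j}-\prod_{j>i}(d_{j}-k)\Big).
$$
Consequently $A_{m}(R)$ contains a class of degree
$\deg V\prod_{j>i}(d_{j}-k)$, which is non-zero because $k<d$. It follows that
$\dim M_{k+1}\geqslant m=v-(b-1)$.
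\end{proof}

The linear projection $(y,z_{1},\ldots,z_{d})\mapsto(y,z_{1})$ defines a
finite morphism $M_{d}\to X$. Its image $T$ is closed, and
$\dim T\geqslant c-1$ by Lemma~\ref{lemma:secants}. The form $F$ induces a
section of $(\NN')^{\vee}(d)$. Let $Z\subset X$ be the zero locus of this
section. It consists of the points where the differential of $F$ is a linear
combination of those of $F_{1},\ldots,F_{i}$.

\begin{lemma}
\label{lemma:disjoint}
The sets $Z$ and $T$ are disjoint.
\end{lemma}

\begin{proof}
Let $(y,z_{1},\ldots,z_{d})\in M_{d}$ and $x=(y,z_{1})$. The polynomial
$F(y,z)$ has degree $d$ in $z$ and leading coefficient $F(p)\ne 0$, so
$$
F(y,z)=F(p)(z-z_{1})\cdots(z-z_{d}).
$$
Let $\mu$ be the multiplicity of its root $z_{1}$. The line through $p$ and
$x$ lies in $Y$, and every form in $I$ vanishes on this line to order at least
$\mu$ at $x$. If $x\in Z$, then a local equation of $F$ on $Y$ lies in
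$\mathfrak{m}_{x}\mathcal{I}_{X/Y}$. So $F$ vanishes on the line to order at
least $\mu+1$ at $x$, contrary to the definition of $\mu$.
\end{proof}

\begin{lemma}
The set $Z$ is empty.
\end{lemma}

\begin{proof}
Suppose otherwise. Every component of $Z$ has codimension at most $b$ in $X$.
They cannot all have codimension $b$, since then a non-zero effective cycle
would represent
$$
c_{b}\big((\NN')^{\vee}(d)\big)=\prod_{j>i}(d-d_{j})\,H^{b}=0.
$$
So $Z$ has a component $Z_{0}$ of codimension
$l\leqslant b-1\leqslant c-1$. By Theorem~\ref{theorem:Larsen}, its cohomology
class is a positive multiple of $H^{l}$. Hence $Z_{0}$ meets every subvariety
of $X$ of dimension at least $l$. In particular it meets $T$, which
contradicts Lemma~\ref{lemma:disjoint}.
\end{proof}

We may therefore take $F_{i+1}=F$. This completes the induction and the proof
of Theorem~\ref{theorem:main}.

\end{document}
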